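# The Figotin–Pastur asymptotics fails for the skew-shift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Han, Lemm and Schlag conjectured that the Lyapunov exponent of the skew-shift Schrödinger operator obeys the weak-coupling law L ∼ Cλ² of random potentials. We disprove this. For almost every frequency, liminf L/λ² = 0 at the energy E = 0 that they considered. For almost every frequency, and for every frequency of bounded type, L/λ² fails to converge at almost every energy in (−2,2). In contrast, for Diophantine frequencies slightly smaller than λ², we prove the random formula at every energy away from 0 and the band edges. In particular the exponent is positive at all these energies.

## 1. Introduction

Let ω ∈ (0,1) be irrational, and put e(t) = exp(2πit). For (x,y) ∈ 𝕋² set
$$x_n=x+ny+\tfrac12n^2\omega,\qquad y_n=y+n\omega,\qquad W_n=e(x_n),\qquad v_n=W_n+W_n^{-1}.$$
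Thus (xₙ,yₙ) = Tⁿ(x,y) for the skew-shift T(x,y) = (x+y+ω/2, y+ω). Translating y by ω/2 gives the usual phase x+ny+n(n−1)ω/2. The equation
$$\psi_{n+1}+\psi_{n-1}+\lambda v_n\psi_n=E\psi_n$$
has transfer matrices and Lyapunov exponent
$$M_n=\prod_{j=n-1}^{0}\begin{pmatrix}E-\lambda v_j&-1\\1&0\end{pmatrix},\qquad L_n=\frac1n\mathbb E\log|M_n|,\qquad L(\lambda,E)=\lim_{n\to\infty}L_n .$$
Here 𝔼 is integration over 𝕋² and |·| is the operator norm. We write ‖·‖ₚ for the Lᵖ(𝕋²) norm and ‖t‖ for the distance from t to ℤ. The Pauli matrices are σ₁, σ₂, σ₃.

### Previous results

For independent bounded potentials with mean 0 and variance 2, the Figotin–Pastur formula [PF] states that
$$L(\lambda,E)=\frac{\lambda^2}{4-E^2}(1+o(1)),\qquad \lambda\to0,\quad 0<|E|<2. \tag{1}$$
At E = 0 it holds with a different positive constant. Analogues are known for strongly mixing potentials [CS, SS].

The skew-shift potential is pairwise independent and is expected to behave in the same way. It is conjectured that L > 0 for all λ > 0 and all E. Han, Lemm and Schlag [HLS2, §1 and §2.1] further conjectured that
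$$L(\lambda,0)\sim C\lambda^2\quad\text{with } C>0, \tag{2}$$
and supported this by perturbation theory. They also formulate the conjecture for the growth rate of 𝔼 tr Mₙ\*Mₙ. That rate equals 2L, by Jensen's inequality and Furman's uniform upper bound [F].

The best previous results that I know are the following.

- Herman [H] proved L ≥ log λ. Large coupling is treated further in [BGS] and, recently, in [WPP].
- Bourgain [B1, B2] proved that, for small λ and for ω small depending on λ, L > 0 outside a set of energies of small measure. He gives no quantitative lower bound.
- Krüger proved L ≥ cλ² outside a small set of energies for skew-shifts whose dimension grows as λ → 0 [K1]. He also proved positivity near E = 0 for a different sampling function [K2].
- For the golden mean there is a conditional finite-size criterion [HLS1], partly checked numerically in [KL].

### New results

Let aₛ be the partial quotients of ω and pₛ/qₛ its convergents. Call an index s *B-good* if aᵣ ≤ B·2^{s−r} for all r ≤ s. Let 𝒟 be the set of ω that have infinitely many B-good indices for some B.

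Every ω of bounded type lies in 𝒟. So does almost every ω, because a given index fails to be B-good only on a set of Gauss measure O(1/B).

**Theorem 1.**

(a) For every ω ∈ 𝒟 and almost every E ∈ (−2,2),
$$\liminf_{\lambda\to0}\frac{L(\lambda,E)}{\lambda^2}=0,\qquad \limsup_{\lambda\to0}\frac{L(\lambda,E)}{\lambda^2}\ge\frac1{4-E^2}.$$

(b) For almost every ω, $\liminf_{\lambda\to0}L(\lambda,0)/\lambda^2=0$. Hence (2) is false.

(c) There is an absolute c > 0 with the following property. Let ω be of bounded type and let K ⊂ (−2,2) be a compact interval of positive length. For all small λ,
$$\min_{E\in K}L(\lambda,E)\le\lambda^{2+c},$$
while L ≥ λ²/8 on a subset of K whose measure is bounded below independently of λ.

The second theorem removes the exceptional energies from Bourgain's result, away from 0 and ±2, and gives the sharp asymptotics.

**Theorem 2.** There is an absolute β ∈ (0,1/100) with the following property. Let K ⊂ (−2,2)∖{0} be compact and let 0 < λ < λ₀(K). Suppose that
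$$\lambda^{2+4\beta}\le\omega\le\lambda^{2+2\beta},\qquad \|j\omega\|\ge\lambda^3j^{-2}\quad(j\ge1). \tag{3}$$
Then for **every** E ∈ K,
$$L(\lambda,E)=\frac{\lambda^2}{4-E^2}\bigl(1+O_K(\lambda^\beta)\bigr).$$

The Diophantine condition removes a set of measure at most 4λ³, which is a vanishing proportion of the interval in (3).

The full positivity conjecture remains open. Also, (b) does not decide the single energy E = 0 for the golden mean.

### The idea

Theorem 1 uses the mechanism that Marty and Sølna [MS] applied to waves in long-range correlated media. They write the propagator as a linear equation driven by three paths: the integrated medium and its two modulations at twice the wave number. Lyons's rough path continuity theorem replaces any mixing assumption. The three paths collapse onto one line, so the limiting propagator is a single exponential and the pulse is not attenuated.

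The skew-shift has an arithmetic collapse of the same kind. For each integer h,
$$W_n\,e(\pm hy_n)=e(-h^2\omega/2)\,W_{n\pm h}. \tag{4}$$
At the energy 2cos(πhω), modulation is therefore just a delay, up to a phase. If ‖h²ω‖ is also small, the three paths collapse onto a line of *nilpotent* matrices, and such a line produces no exponential growth. Our paths are rougher than those in [MS], so we must also control their second iterated sums.

## 2. A rough path bound for the exponent

Given matrices ξₙ and an interval I of integers, let P_I be the product of the matrices 1+ξₙ, n ∈ I, with later factors on the left. Put
$$X_I=\sum_{n\in I}\xi_n,\qquad Y_I=\sum_{m,n\in I,\ m>n}\xi_m\xi_n,\qquad w_I=|X_I|+|Y_I|^{1/2}.$$
When the length #I is a power of two, put
$$\Sigma_I=\sum_{I'\subseteq I}(\#I/\#I')^{1/20}\min(1,w_{I'}^3),$$
where I′ runs over the dyadic subintervals of I.

The next lemma is a discrete form of Lyons's estimate, in the spirit of Davie [D] and Cass–Litterer–Lyons [CLL].

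**Lemma 3.** For any operator norm, if all |ξₙ| ≤ 1, then log|P_I| ≤ C(1+Σ_I) with C absolute.

*Proof.* Let ρ = 2^{1/20} and C₁ = 6/(ρ−1). Fix κ ∈ (0,1) so small that κ₁ := κ+κ²+C₁κ³ ≤ (ρ−1)/2. Label the earlier and later halves of I by − and +. Then Σ_I ≥ ρ(Σ₊+Σ₋).

Put R_I = P_I−1−X_I−Y_I. We claim that |R_I| ≤ C₁Σ_I whenever Σ_I ≤ κ³. For a single point, R_I = 0. Otherwise Y_I = Y₊+Y₋+X₊X₋, so
$$R_I=X_+Y_-+Y_+X_-+Y_+Y_-+R_+P_-+(1+X_++Y_+)R_- .$$
By induction,
$$|R_I|\le3(w_+^3+w_-^3)+(1+\kappa_1)C_1(\Sigma_++\Sigma_-)\le C_1\rho(\Sigma_++\Sigma_-)\le C_1\Sigma_I .$$
This proves the claim. In particular |P_I| ≤ 2 when Σ_I ≤ κ³.

When Σ_I > κ³, we claim that log|P_I| ≤ C₂Σ_I, where C₂ = 2κ⁻³/(1−1/ρ). This is clear for a single point. Otherwise induction gives log|P_I| ≤ 2+C₂(Σ₊+Σ₋) ≤ 2+C₂Σ_I/ρ ≤ C₂Σ_I. ∎

Now write E = 2cos k+η with sin k ≠ 0. Put φₙ = φ₀+kn and uₙ = (cos φₙ, sin φₙ)ᵀ, where φ₀ may depend on y. Define vectors zₙ by ψₙ = uₙᵀzₙ and ψₙ₋₁ = uₙ₋₁ᵀzₙ. The Schrödinger equation becomes zₙ₊₁ = (1+ξₙ)zₙ, where
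$$\xi_n=\frac{\lambda v_n-\eta}{\sin k}\,Ju_nu_n^T,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}. \tag{5}$$
This change of variables is bounded and has bounded inverse. Cut a long product into blocks of dyadic length N and apply Lemma 3 to each block. If all |ξₙ| ≤ 1, we obtain
$$L(\lambda,E)\le\frac CN+C\sum_{\ell=1,2,4,\dots,N}\Bigl(\frac N\ell\Bigr)^{1/20}\frac1\ell\,\sup_{\#I=\ell}\mathbb E\min(1,w_I^3). \tag{6}$$
We may compute w_I in any fixed operator norm.

## 3. Collapse of the driving path

In this section constants may depend on a lower bound for |sin k|. Define the nondecreasing function
$$Q(\ell)=\min_s\,(\ell^2/q_s+q_s).$$
For every real ζ and every interval I of at most ℓ integers,
$$\Bigl|\sum_{r\in I}e(\omega r^2+\zeta r)\Bigr|^2\le CQ(\ell), \tag{7}$$
$$\sum_{r\in I}\min(\ell,\|r\omega+\zeta\|^{-1})^2\le C\ell Q(\ell). \tag{8}$$
Estimate (7) is the classical logarithm-free bound for quadratic Weyl sums [FJK, Theorem 6]. For (8), note that any q = qₛ consecutive points rω are 1/(2q)-separated modulo 1. They therefore contribute O(ℓ²+qℓ), and there are at most ℓ/q+1 such groups.

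**Lemma 4.** Let η = 0 and #I = ℓ.

(i) We have $\|X_I\|_2\le C\lambda\sqrt\ell$ and $\|w_I\|_4^4\le C\lambda^4\ell Q(\ell)$.

(ii) Suppose that k = πhω and φ₀ = πhy, where h, H are integers with 1 ≤ h ≤ H ≤ ℓ. Put δ = ‖h²ω‖. Then X_I = s_I𝒩+X′_I, where s_I is a scalar and
$$\|s_I\|_2\le C\lambda\sqrt\ell,\qquad \|X_I'\|_4^4\le C\lambda^4\bigl(HQ(H)+\delta^4\ell Q(\ell)\bigr).$$
The matrix 𝒩 depends only on h and ω. Its only nonzero entry is off the diagonal and equals ±1. Moreover,
$$\|Y_I\|_2^2\le C\lambda^4\ell\bigl(Q(H)+\delta^2Q(\ell)\bigr).$$

*Proof. First level.* Let $S=\sum_{n\in I}W_ne(n\zeta)$. Then ‖S‖₂² = ℓ. We have
$$W_{n+r}\overline{W_n}=e(ry+rn\omega+r^2\omega/2). \tag{9}$$
Parseval's identity in y, applied to |S|², together with (8) gives ‖S‖₄⁴ ≤ CℓQ(ℓ). Since
$$u_nu_n^T=\tfrac12(1+\sigma_3\cos2\phi_n+\sigma_1\sin2\phi_n),$$
the bounds on X_I needed for (i) follow.

In case (ii), 2φₙ = 2πhyₙ. Choose ς = ±1 with |e(−h²ω/2)−ς| ≤ πδ. By (4),
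$$\sum_{n\in I}W_ne(\pm hy_n)=(\varsigma+O(\delta))\sum_{n\in I}W_n+\text{two boundary sums of length }h.$$
This gives the decomposition, with 𝒩 = ½J(1+ςσ₃) and $s_I=(\lambda/\sin k)\sum_{n\in I}v_n$.

*Second level.* We have
$$\xi_m\xi_n=-(\lambda/\sin k)^2\,v_mv_n\sin(k(m-n))\,Ju_mu_n^T .$$
Up to complex conjugation and unimodular factors, it therefore suffices to estimate
$$U=\sum_{m>n}W_m\overline{W_n}\sin(k(m-n))\,\chi,\qquad V=\sum_{m>n}W_mW_n\sin(k(m-n))\,\chi,$$
where χ is $e^{\pm ik(m-n)}$ or $e^{\pm ik(m+n)}$.

By (9) and Parseval, for some ν ∈ {0,±1},
$$\|U\|_2^2\le\sum_{r=1}^{\ell}\sin^2(kr)\min(\ell,1/d_r)^2,\qquad d_r=\|r\omega+\nu k/\pi\|.$$
This is O(ℓQ(ℓ)) by (8). In case (ii), dᵣ = ‖(r+νh)ω‖, so ‖hrω‖ ≤ hdᵣ+δ. Hence
$$|\sin kr|\min(\ell,1/d_r)\le\pi\min(H,1/d_r)+\pi\delta\min(\ell,1/d_r).$$
Apply (8) to both terms, on blocks of length H for the first. This gives ‖U‖₂² ≤ Cℓ(Q(H)+δ²Q(ℓ)).

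For V, put j = m+n and r = m−n. Then
$$W_mW_n=e(2x+jy+\omega j^2/4)\,e(\omega r^2/4).$$
For fixed j, the variable r runs through a progression of difference 2 with at most ℓ terms. Let $\mathcal G_a=\sum_r e(\omega r^2/4)e^{iakr}$, summed over this progression. Parseval gives
$$\|V\|_2^2\le C\ell\max_j\max_{\nu\in\{0,\pm1\}}|\mathcal G_{\nu+1}-\mathcal G_{\nu-1}|^2.$$
By (7), |𝒢ₐ|² ≤ CQ(ℓ), which completes (i). In case (ii), completing the square gives
$$\mathcal G_a=e(-a^2h^2\omega/4)\sum_re\bigl(\omega(r+ah)^2/4\bigr).$$
For a = ν±1, the two prefactors have ratio e(−νh²ω) = 1+O(δ). The two progressions r+ah are translates of each other by 2h, so the two sums differ by two sums of at most h terms. By (7),
$$|\mathcal G_{\nu+1}-\mathcal G_{\nu-1}|^2\le C\bigl(Q(H)+\delta^2Q(\ell)\bigr).\qquad∎$$

Call an integer H *A-tempered* if Q(ℓ) ≤ A√(ℓH) for 1 ≤ ℓ ≤ H. In that case Q(ℓ) ≤ (ℓ/H)²Q(H) ≤ Aℓ²/H for ℓ ≥ H.

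**Proposition 5.** Let H be A-tempered and put τ = λ²H. The constants and smallness thresholds below depend only on A and on a lower bound for |sin k|.

(i) If 1 ≤ τ ≤ 2 and λ is small, then L(λ, 2cos k) ≤ Cλ².

(ii) Let τ be small and let k = πhω with 1 ≤ h ≤ H. If
$$\|h^2\omega\|\le\tau^2,\qquad |E-2\cos k|\le\tau^3/H,$$
then L(λ,E) ≤ Cτ^{1/10}λ².

*Proof.* For η = 0 and ℓ ≤ H, Lemma 4(i) gives
$$\|w_I\|_4\le C\tau^{1/2}(\ell/H)^{3/8},\qquad\text{so}\qquad \ell^{-1}\mathbb Ew_I^3\le C\lambda^2\tau^{1/2}(\ell/H)^{1/8}. \tag{10}$$
Since 1/8 > 1/20, (6) with H/2 < N ≤ H proves (i).

For (ii), take φ₀ = πhy and a dyadic N with Hτ⁻² ≤ N < 2Hτ⁻². Let H ≤ ℓ ≤ N, so that δℓ/H ≤ 2. For η = 0, Lemma 4(ii) shows that w′_I := |X′_I|+|Y_I|^{1/2} satisfies
$$\|w_I'\|_4\le C\tau^{1/2}(\ell/H)^{1/4}. \tag{11}$$

Now let η = E−2cos k. For ℓ ≤ N we have b := |η|ℓ ≤ 2τ min(1,ℓ/H). Including η in (5) changes X_I by O(b), and we add this change to X′_I. By Minkowski's inequality and Lemma 4(i), it changes Y_I by O(bλ√ℓ+b²) in L². Hence (10) and (11) remain valid.

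Put t = τ^{1/10}. Use the norm Z ↦ |DZD⁻¹|, where D is whichever of diag(1,t) and diag(t,1) gives 𝒩 norm t. This norm is at most t⁻¹ times the original one. In particular each ξₙ has norm at most Cλ/t ≤ 1. Let w̃_I denote w_I computed in the new norm.

For ℓ ≤ H we have w̃_I ≤ w_I/t. For ℓ ≥ H we have w̃_I ≤ t|s_I|+w′_I/t, and so
$$\min(1,\tilde w_I^3)\le C\bigl(t^2|s_I|^2+t^{-3}w_I'^{\,3}\bigr).$$
Since t² = t⁻³τ^{1/2} = τ^{1/5}, in both ranges
$$\ell^{-1}\mathbb E\min(1,\tilde w_I^3)\le C\lambda^2\tau^{1/5}\min\bigl(1,(\ell/H)^{1/8}\bigr).$$
Now (6) gives L ≤ Cτλ²+C(N/H)^{1/20}τ^{1/5}λ² ≤ Cτ^{1/10}λ². ∎

## 4. Proof of Theorem 1

We first show that (1) does hold after averaging over the energy.

**Lemma 6.** For every irrational ω and every compact interval K ⊂ (−2,2),
$$\lim_{\lambda\to0}\lambda^{-2}\int_KL(\lambda,E)\,dE=\int_K\frac{dE}{4-E^2}.$$

*Proof.* Let $\mathcal H_\lambda$ be the Schrödinger operator. The Thouless formula [PF] states that $L(\lambda,z)=\mathbb E(\log|z-\mathcal H_\lambda|)_{00}$. Let s = Im z > 0 and $\mathcal R_\lambda=(z-\mathcal H_\lambda)^{-1}$. Since 𝔼(·)₀₀ is a trace on covariant operators,
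$$\partial_\lambda L=-\operatorname{Re}\mathbb E\,[v_0(\mathcal R_\lambda)_{00}].$$
We have 𝔼v₀ = 0, 𝔼v₀² = 2, and 𝔼v₀vₙ = 0 for n ≠ 0. Also $(\mathcal R_0)_{00}^2=(z^2-4)^{-1}$. By the resolvent identity, the harmonic functions $f_\lambda(z)=\lambda^{-2}(L(\lambda,z)-L(0,z))$ therefore satisfy
$$|f_\lambda(z)|\le Cs^{-2},\qquad f_\lambda(z)=\operatorname{Re}\frac1{4-z^2}+O(\lambda s^{-3}).$$

For φ smooth and compactly supported in (−2,2), put $g(s)=\int\varphi(E)f_\lambda(E+is)\,dE$. By harmonicity, $g^{(4)}(s)=\int\varphi^{(4)}f_\lambda\,dE=O(s^{-2})$, uniformly in λ. Monotone convergence in the Thouless formula and Taylor's formula give
$$\lambda^{-2}\int\varphi L\,dE=g(0+)=\sum_{j=0}^3\frac{(-1)^j}{j!}g^{(j)}(1)+\frac16\int_0^1s^3g^{(4)}(s)\,ds .$$
By dominated convergence, the right side tends to the same expression for Re(4−z²)⁻¹. That expression equals ∫φ(E)(4−E²)⁻¹dE. Since L ≥ 0, the result for intervals follows. ∎

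**Good indices give tempered scales.** Let s be B-good, and let qᵣ₋₁ ≤ ℓ ≤ qᵣ with r ≤ s. Then
$$Q(\ell)\le2\min(\ell^2/q_{r-1},\,q_r)\le2\sqrt{\ell q_r}\,(q_r/q_{r-1})^{1/4}.$$
Here qᵣ/qᵣ₋₁ ≤ 2B·2^{s−r} and qᵣ ≤ 2·2^{−(s−r)/2}qₛ. Hence qₛ is A-tempered, with A depending only on B.

**Part (a).** Let H = qₛ run through the B-good indices, and fix a small τ > 0. Let Ωₛ be the set of θ ∈ (0,1) within distance τ³/(7H) of some point hω mod 2 with 1 ≤ h ≤ H and ‖h²ω‖ ≤ τ². These points are 1/(2H)-separated, so the corresponding intervals are disjoint.

By Weyl's theorem, (hω/2, h²ω) is equidistributed in 𝕋². Thus, for every interval Λ₀ ⊂ (0,1),
$$\operatorname{mes}(\Omega_s\cap\Lambda_0)\to\tfrac27\tau^5\operatorname{mes}\Lambda_0 .$$
So limsup Ωₛ occupies at least a fixed proportion of every interval. By the Lebesgue density theorem it has full measure.

For θ in this set and E = 2cos πθ, Proposition 5(ii) applies with λ = (τ/H)^{1/2} for infinitely many s, provided τ is below a threshold depending on B and E. Hence liminf L/λ² ≤ C(B,E)τ^{1/10}. Letting τ → 0 along a sequence proves the first assertion.

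Along λ = H^{−1/2}, Proposition 5(i) bounds L/λ² uniformly on compact intervals K ⊂ (−2,2). Lemma 6 and the reverse Fatou lemma give
$$\int_K\limsup_s\lambda^{-2}L\,dE\ge\int_K(4-E^2)^{-1}dE .$$
Since K is arbitrary, the second assertion follows.

**Part (b).** Fix B ≥ 4 and a small τ > 0. Whatever a₁,…,aₛ are, some aₛ₊₁ ≤ 2 makes qₛ₊₁ odd. Then some aₛ₊₂ ≤ 4 makes qₛ₊₂ divisible by 4. By bounded distortion of the Gauss map, these choices together with aₛ₊₃ ≥ 4τ⁻³ have conditional probability at least cτ³. If s is B-good, these choices make s+2 B-good.

Apply Lévy's conditional Borel–Cantelli lemma in each residue class of s modulo 3. It shows that almost every ω with infinitely many B-good indices has infinitely many B-good indices s such that
$$4\mid q_s,\qquad a_{s+1}\ge4\tau^{-3}.$$
For such s put H = qₛ and h = H/2. Then h is even, pₛ is odd, and |hω−pₛ/2| ≤ τ³/(8H). Consequently
$$|2\cos\pi h\omega|\le\tau^3/H,\qquad\|h^2\omega\|\le\tau^2.$$
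Proposition 5(ii) gives liminf L(λ,0)/λ² ≤ C(B)τ^{1/10}. Let τ → 0 along a sequence, and then take the union over integers B.

**Part (c).** For bounded type, Q(ℓ) ≤ Cℓ, so every H is A-tempered with the same A. Weyl differencing and the Erdős–Turán–Koksma inequality show that the points (hω/2, h²ω), h ≤ H, have discrepancy O(H^{−c₀}), for some absolute c₀ ∈ (0,1].

Take H = ⌈λ^{−2+c₀/2}⌉, so that τ ∼ λ^{c₀/2} and H^{−c₀} = o(τ²). Then some h ≤ H satisfies 2cos πhω ∈ K and ‖h²ω‖ ≤ τ². At this energy Proposition 5(ii) gives L ≤ Cλ^{2+c₀/20}. This proves the first claim with c = c₀/21.

The second claim follows from Lemma 6, the inequality (4−E²)⁻¹ ≥ 1/4, and the bound L ≤ Cλ² of Proposition 5(i). ∎

## 5. Proof of Theorem 2

As in [B1], we view the potential as an almost Mathieu potential with slowly drifting frequency. Each passage through a main resonance is a Landau–Zener transition. We compute these transitions, show that consecutive ones rarely cancel, and then run a variant of the induction in [BGS].

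Write E = 2cos k with k = πθ and 0 < θ < 1. Put
$$\gamma=\frac{\lambda^2}{4-E^2},\qquad \varepsilon=\frac\lambda{2\sin k},\qquad \mu=\frac\lambda{\sqrt\omega}\in[\lambda^{-\beta},\lambda^{-2\beta}],\qquad F_n=\log|M_n|.$$
Implied constants may depend on K, but all exponents are absolute. Note that ‖θ‖ and ‖2θ‖ are bounded below.

We use three known tools.

- **Avalanche principle** [GS, Proposition 2.2]. Let Z₁,…,Zₘ be unimodular 2×2 matrices with |Zⱼ| ≥ R > m and |Zⱼ₊₁Zⱼ| > R^{−1/2}|Zⱼ₊₁||Zⱼ|. Then
$$\log|Z_m\cdots Z_1|=\sum_{j=1}^{m-1}\log|Z_{j+1}Z_j|-\sum_{j=2}^{m-1}\log|Z_j|+O(m/R).$$
- **Cartan's estimate.** Let f be holomorphic with |f| ≤ 1 on a disc of radius r centred at a real point x₀. Suppose |f(x₀)| ≥ e^{−m} with m ≥ 1. Then the set of real x with |x−x₀| ≤ r/6 and |f(x)| < e^{−t} has measure at most Cr·e^{−ct/m}.
- **Splitting lemma** [BGS, Lemma 2.3]. Let u be continuous, 1-periodic, subharmonic and O(1) on |Im x| < 1. If u is within ϵ of a constant in L¹(𝕋), then its BMO(𝕋) norm is O(√ϵ).

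### 5.1 One sweep of the frequency

Fix y, and allow x to be complex with |Im x| ≤ 1/μ. Let Dₐ = exp(iaσ₃) and v(x) = e(x)+e(−x). In the coordinates $\psi_n-e^{\mp ik}\psi_{n-1}$, the n-th transfer matrix is 𝒜(xₙ), where
$$\mathcal A(x)=(1+i\varepsilon v(x)G)D_k,\qquad G=\begin{pmatrix}1&-1\\1&-1\end{pmatrix}.$$
For real x it lies in SU(1,1), which is unitarily conjugate to SL₂(ℝ). The local frequency αₙ = xₙ₊₁−xₙ does not depend on x, and it increases by ω at each step.

**Normal forms.** For a matrix-valued trigonometric polynomial B, put $\tilde B=D_kBD_{-k}$ and $\partial B=B(\cdot+\alpha)-\tilde B$. The operator ∂ multiplies the mode e(jx) of the entry (a,b) by the divisor e(jα)−e((b−a)θ). Below, d is a lower bound, up to a constant, for the divisors that we invert. We always have d ≥ λ^{4/5}.

Write ivG = R+∂B₁, where R consists of the modes that we choose to keep. With B = 1+εB₁, direct expansion gives
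$$B(x+\alpha)^{-1}\mathcal A(x)B(x)=(1+\varepsilon R(x))D_k+O(\lambda^2/d). \tag{12}$$

If R = 0, we can go one order further. The two diagonal entries of $ivG\tilde B_1$ have means
$$\sum_{j=\pm1}\Bigl(\frac1{e(j\alpha\pm\theta)-1}-\frac1{e(j\alpha)-1}\Bigr).$$
These are complex conjugates. They are purely imaginary, because Re(e(t)−1)⁻¹ = −1/2. So the diagonal mean is icσ₃ with c real and c = O(1/d). Solve $\partial B_2=ivG\tilde B_1-ic\sigma_3$ and take B = 1+εB₁+ε²B₂. Then
$$B(x+\alpha)^{-1}\mathcal A(x)B(x)=D_{k+\varepsilon^2c}+O(\lambda^3/d^2). \tag{13}$$

In both cases B = 1+O(λ/d). Replacing αₙ by αₙ₊₁ changes B by O(λω/d²), which the stated errors absorb. So the conjugations telescope along the orbit.

Put Δ = λ^{3/5}. Divide the integers into maximal runs of three types:

- *kicks*, where ‖αₙ−θ‖ < Δ or ‖αₙ+θ‖ < Δ;
- *phase runs*, where ‖αₙ‖ < Δ;
- *quiet runs*, which make up the rest.

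**Quiet runs.** Let dₙ be the minimum of ‖jαₙ−νθ‖ over j ∈ {1,2} and ν ∈ {0,±1}. Where dₙ ≥ λ^{4/5}, use (13). The errors sum to
$$O\bigl(\lambda^3/(\omega\lambda^{4/5})\bigr)=O(\mu^2\lambda^{1/5}).$$
On the remaining O(λ^{4/5}/ω) steps use (12) with R = 0 and d = Δ. These errors also sum to O(μ²λ^{1/5}). We switch between the two forms only O(1) times. Hence the product over the run is Dₐ+O(μ²λ^{1/5}), with a real and independent of x.

**Phase runs.** Use (12) with R = ivσ₃ and d = 1. Each step becomes $D_{k+\varepsilon v_n}+O(\lambda^2)$. By van der Corput's second derivative test, every partial sum of εvₙ over the run has the form ce(x)+c̄e(−x) with |c| = O(μ). Its imaginary part is O(1) in our strip. So the product over the run is
$$D_{a+ce(x)+\bar ce(-x)}+O(\mu^2\lambda^{1/5}), \tag{14}$$
with a real, and a and c independent of x.

**Kicks.** Near αₙ = θ, use (12) with d = 1 and $R=D_{\pi x}\sigma_2D_{-\pi x}$. Up to O(λ²), each step becomes
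$$D_{\pi x_n}\,\bigl[(1+\varepsilon\sigma_2)D_{\pi(\theta-\alpha_{n-1})}\bigr]\,D_{-\pi x_{n-1}}.$$
On the kick, write αₙ₋₁−θ ≡ ω(n−n₀) mod 1, with n₀ real and ω|n−n₀| = O(Δ). Put tₙ = √(πω)(n−n₀+½) and g = ε/√(πω) ≍ μ. By Duhamel's formula, the bracket equals ±U(tₙ,tₙ₋₁)+O(λΔ), where U is the propagator of
$$\partial_tU=(g\sigma_2-it\sigma_3)U .$$
Put
$$\Lambda=\int_{-g}^g\sqrt{g^2-t^2}\,dt=\frac{\pi g^2}2=\frac\gamma{2\omega}.$$
We claim that
$$|U(t,s)|\le g^C\exp\int_s^t\sqrt{(g^2-u^2)_+}\,du\qquad(s\le t), \tag{15}$$
$$|U(t,s)|\ge g^{-C}e^\Lambda\qquad(s\le-g,\ t\ge g). \tag{16}$$

The equation is unitarily equivalent to the system a′ = (g+t)b, b′ = (g−t)a. The region ||t|−g| ≤ 1/g contributes a bounded factor. Outside it use the variables (a/r, rb), where r = |(g+t)/(g−t)|^{1/4}. The off-diagonal part of the new generator has norm √|g²−t²|, and it is antisymmetric for |t| > g. The diagonal part has norm |r′/r|, whose integral is O(log g). Also r^{±1} = O(√g). Gronwall's inequality gives (15).

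On [−g,g], the solution starting at (1,1) stays positive and satisfies (ab)′ ≥ 2√(g²−t²)·ab. Hence |U(g,−g)| ≥ e^Λ. The two outer propagators are unimodular, so (15) also bounds their inverses. This gives (16).

The kick covers [−g,g], because Δ ≫ λ. Its local errors sum to O(λΔ²/ω) = O(μ²λ^{1/5}). Expand the product in these errors, and apply (15) between consecutive error factors. By (16), the relative error is O(μ^Cλ^{1/5}).

We now fix β so small that this error and the errors of the other runs are O(λ^{1/10}), and that λ^{1/10} = o(μ⁻³).

The propagator over the whole kick lies in SU(1,1). It therefore equals $D_{b'}\exp(\sigma_1\log\kappa)D_b$ with b, b′ real, and log κ = Λ+O(log μ) by (15) and (16).

Near αₙ = −θ the same argument applies, with xₙ replaced by −xₙ and tσ₃ by −tσ₃. The resulting equation is unitarily equivalent to the previous one.

Put Π = ½(1+σ₁). We conclude that the product over a kick at ±θ is
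$$\mathcal K=\kappa\bigl(D_{\pm\pi x+b'}\,\Pi\,D_{\mp\pi x+b}+O(\lambda^{1/10})\bigr), \tag{17}$$
with new real constants b, b′. The numbers κ, b, b′ do not depend on x.

### 5.2 Consecutive kicks rarely cancel

Let 𝒦ⱼ be the successive kicks. Their signs alternate. Let Zⱼ be the product over the steps between 𝒦ⱼ and 𝒦ⱼ₊₁. It has the form (14), possibly with c = 0.

Let fⱼ(x) be the (1,1) entry of 𝒦ⱼ₊₁Zⱼ𝒦ⱼ/(κⱼκⱼ₊₁). It is holomorphic and O(1) on |Im x| ≤ 1/μ. Since $\Pi D_\Theta\Pi=(\cos\Theta)\Pi$, for real x we have
$$|f_j(x)|=\tfrac12|\cos\Theta(x)|+O(\lambda^{1/10}),\qquad \Theta(x)=\pm2\pi x+a+ce(x)+\bar ce(-x).$$
Whatever a and c are,
$$\Theta(x+3s)-\Theta(x)-(1+2\cos2\pi s)\bigl(\Theta(x+2s)-\Theta(x+s)\bigr)=\pm4\pi s(1-\cos2\pi s).$$
Take s = 1/(18μ). Then Θ oscillates by at least a constant times μ⁻³ on every interval of length 1/(6μ). Each such interval therefore contains a point where |fⱼ| is at least a constant times μ⁻³. Cartan's estimate, summed over these intervals, gives
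$$\operatorname{mes}\{x\in\mathbb T:|f_j(x)|<e^{-\mu}\}\le e^{-\sqrt\mu}.$$

Let n₁ = ⌈λ⁻²⁰⌉ and m ∈ {n₁, 2n₁}. The first m steps contain 2mω+O(1) kicks. The blocks Zⱼ𝒦ⱼ have log-norm Λ+O(log μ), and Λ ≍ μ². Outside a set of x of measure at most $me^{-\sqrt\mu}$, each product of two consecutive blocks loses at most μ+O(1) in log-norm. The incomplete blocks at the two ends contribute O(1/ω).

So, for every y and for x outside that set, the avalanche principle gives
$$F_m=(2m\omega+O(1))(\Lambda+O(\mu))+O(1/\omega)=m\gamma\,(1+O(1/\mu)). \tag{18}$$

### 5.3 Passage to infinite volume

Put Γ(n) = 2L₂ₙ−Lₙ, and let b ≥ 2 be a large absolute integer, chosen below. Call n *regular* if, for m ∈ {n,2n} and every y,
$$\operatorname{mes}\{x:|F_m(x,y)/m-\gamma|>\gamma/50\}\le n^{-2b}.$$
By (18), for small λ the scale n₁ is regular and Γ(n₁) = γ(1+O(1/μ)).

**Lemma 7.** If n ≥ n₁ is regular and M ∈ {nᵇ, 2nᵇ}, then for every y
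$$\int_{\mathbb T}|F_M(x,y)/M-\Gamma(n)|\,dx\le C/n. \tag{19}$$

*Proof.* Put P = M/n and Φ = F₂ₙ−Fₙ, so that 𝔼Φ = nΓ(n). We have γn ≥ 2√n. So the avalanche principle applies to the blocks of length n, outside a set of x of measure at most 2Pn^{−2b}. There it gives
$$F_M=\sum_{j<P}\Phi\circ T^{jn}+O(n).$$
Both F_M and this sum are O(M) everywhere. It therefore suffices to show that, for each y,
$$\Bigl\|\frac1P\sum_{j<P}\Phi\circ T^{jn}-\mathbb E\Phi\Bigr\|_{L^2(dx)}\le C. \tag{20}$$

The function Fₘ takes values in [0,Cm]. It is a monotone function of tr Mₘ\*Mₘ, which is a trigonometric polynomial of degree O(m) in x and O(m²) in y. Hence Φ has variation O(n²) in x and O(n³) in y. Write $\Phi=\sum_l\Phi_l(y)e(lx)$. Then |Φₗ| ≤ Cn²/|l| for l ≠ 0, and each Φₗ has supremum and variation O(n³).

The modes |l| > n⁴ contribute O(1) to (20). By the Koksma–Hlawka inequality, each remaining mode contributes at most C(1+|l|)n³𝔡. Here 𝔡 is the discrepancy in 𝕋² of the points
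$$(jny+\tfrac12j^2n^2\omega,\ y+jn\omega),\qquad 0\le j<P.$$
These contributions sum to O(n¹¹𝔡).

By (3), ‖rω‖ ≥ n⁻¹r⁻² for all r ≥ 1. Weyl differencing and the Erdős–Turán–Koksma inequality then give 𝔡 ≤ Cn^C P^{−c}, uniformly in y and with absolute constants. Since P ≥ n^{b−1}, a large absolute b gives 𝔡 ≤ Cn⁻¹¹. This proves (20). ∎

Integrating (19) in y gives |L_M−Γ(n)| ≤ C/n. Hence
$$|\Gamma(n^b)-\Gamma(n)|\le C/n. \tag{21}$$

The function x ↦ F_M(x,y)/M is subharmonic and bounded on |Im x| < 1. By (19), the splitting lemma and the John–Nirenberg inequality,
$$\operatorname{mes}\{x:|F_M/M-\Gamma(n)|>\gamma/100\}\le Ce^{-c\gamma\sqrt n}\le(n^b)^{-2b}.$$
The last step uses γ ≥ n^{−1/10}/4. So nᵇ is regular whenever n is regular and |Γ(n)−γ| ≤ γ/100.

Define nᵢ₊₁ = nᵢᵇ. By induction and (21), every nᵢ is regular and
$$|\Gamma(n_i)-\gamma|\le C\gamma/\mu+C\sum_jn_j^{-1}\le C'\gamma\lambda^\beta\le\gamma/100 .$$
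Since Γ(nᵢ) → L(λ,E), Theorem 2 follows. ∎
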